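\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OOO}{\mathcal{O}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Small ridges and ground fields]{Small ridges of compact hyperbolic Coxeter polytopes and degrees of ground fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact Coxeter polytope in $\HH^3$ has a ridge of width less than $2.64$, and that every compact Coxeter polytope in $\HH^n$, $n\geqslant4$, has a ridge of width less than $1+4.82/(n-1)$. The previous general bounds were $5.75$ and $7$, and the second result confirms a conjecture of Bogachev. Using the same geometric inequality, we lower the bound for the degree of the ground field of an arithmetic hyperbolic reflection group, in arbitrary dimension, from $25$ to $9$.
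\end{abstract}

\maketitle

\section{Introduction}

This paper has two aims. The first is to find, in an arbitrary compact hyperbolic Coxeter polytope, two facets that lie at the ends of an edge and are close to each other (Theorems~\ref{thA} and~\ref{thB}). The second is to derive from estimates of this kind a restriction on arithmetic reflection groups (Theorem~\ref{thC}).

A \emph{Coxeter polytope} is a convex polytope whose dihedral angles have the form $\pi/k$ with integers $k\geqslant2$. Compact Coxeter polytopes in $\HH^n$ are known for $n\leqslant8$. Vinberg showed that they do not exist for $n\geqslant30$ (see \cite{Vin85}), and a recent preprint \cite{Kol26} gives the bound $n\leqslant17$. There are finitely many maximal arithmetic hyperbolic reflection groups up to conjugacy \cite{Nik07,ABSW08}, but they have not been classified. The geometric approach to their classification starts from a small configuration of facets with a bounded Gram matrix.

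We follow the terminology of Bogachev \cite{Bog23}. Let $E$ be an edge of a compact acute-angled polytope $P\subset\HH^n$. It lies in $n-1$ facets $F_1,\dots,F_{n-1}$, and each of its ends lies in one more facet. These two facets $F_n$, $F_{n+1}$ are the \emph{framing facets} of $E$. The collection $F_1,\dots,F_{n+1}$ is the \emph{ridge} associated with $E$. Its \emph{width} is $\cosh\rho(F_n,F_{n+1})$, where $\rho$ is the hyperbolic distance.

Nikulin's method of narrow parts \cite{Nik80,Nik81} gives a ridge of width at most $7$ in every dimension. For polygons this method was refined by Allcock \cite{All12}; see \cite{Mcl26} for a recent application. For compact Coxeter polytopes in $\HH^3$, Bogachev \cite[Theorem~A]{Bog23} obtained the bound $5.75$ by studying the edge farthest from an interior point (see also \cite{Bog19}). To our knowledge, these bounds have not been improved since. Our first result is the following.

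\begin{maintheorem}\label{thA}
Every compact Coxeter polytope in $\HH^3$ has a ridge of width less than $2.64$.
\end{maintheorem}

\begin{remark}
We do not claim that this constant is optimal. Let $\varphi=(1+\sqrt5)/2$. In the compact regular dodecahedron with dihedral angle $\alpha\in(\pi/3,\pi/2]$, all ridges have width $\varphi+\varphi^2\cos\alpha$ (see \S\,\ref{ss:poly}). Hence the optimal constant is at least $\varphi>1.61$. Letting $\alpha\to\pi/3$ gives widths above $2.92$, so Theorem~\ref{thA} is false for general acute-angled polytopes.
\end{remark}

For $n\geqslant4$, the bound $5.75$ is proved in \cite[Corollary~1]{Bog23} only for polytopes with a $3$-face that is itself a Coxeter polytope. Bogachev conjectured \cite[Remark~3]{Bog23} that his theorem extends to all dimensions, with a bound that decreases as the dimension grows. Our second result proves this conjecture.

\begin{maintheorem}\label{thB}
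Every compact Coxeter polytope in $\HH^n$, $n\geqslant4$, has a ridge of width less than
$$
\mathbf t_n=1+\frac{4.82}{n-1}.
$$
In particular, the bound $2.64$ holds for all $n\geqslant3$.
\end{maintheorem}

\begin{remark}
For $n=4,5,6,7,8$, the number $\mathbf t_n$ is less than $2.61$, $2.21$, $1.97$, $1.81$, $1.69$, respectively. A bound of the same order, $1+2/(n-1)$, is proved in \cite[Theorem~B]{Bog23} under the assumption that the ridge of the outermost edge is right-angled. Theorem~\ref{thB} makes no assumption on the angles.
\end{remark}

The ground field of an arithmetic reflection group of finite covolume in $\HH^n$ has degree at most $7$ for $n=2$ \cite{Lin18}, and at most $9$ for $n=3$ \cite{BL14}. For $n\geqslant4$, the best general bound known to us is $25$ \cite{Nik11,BL14}; see also the survey \cite{Bel16}. According to \cite[Remark~3]{Bog23}, the conjectured width bound $5.75$ would lead to $23$. Our third result goes further.

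\begin{maintheorem}\label{thC}
For every $n\geqslant2$, the ground field of an arithmetic reflection group of finite covolume in $\HH^n$ has degree at most $9$ over $\Q$.
\end{maintheorem}

The new part of Theorem~\ref{thC} is the range $n\geqslant4$. The cases $n=2,3$ are used in the proof.

\begin{remark}
As in the work of Nikulin and Bogachev, we fix an interior point and consider a face that is extremal with respect to it. We change the method in two ways. Hyperbolic trigonometry is replaced by one inequality with free parameters (Lemma~\ref{lem:key}), and the distance to an edge is replaced by a function that also depends on its Coxeter diagram. All numerical checks below are evaluations of explicit expressions and can be done by hand.
\end{remark}

\subsection*{Organization of the paper}
The basic inequality is proved in \S\,\ref{sec:prelim}. Theorems~\ref{thA} and~\ref{thB} are proved in \S\,\ref{sec:A} and \S\,\ref{sec:B}. In \S\,\ref{sec:arith} we collect the arithmetic tools and discuss their origin, and in \S\,\ref{sec:C} we prove Theorem~\ref{thC}.

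\section{Preliminaries}\label{sec:prelim}

\subsection{Hyperbolic space and acute-angled polytopes}\label{ss:poly}

We realize $\HH^n$ as a sheet of the hyperboloid $(x,x)=-1$ in $\R^{n,1}$. Let $P\subset\HH^n$ be a compact acute-angled polytope with facets $F_i$ and unit outer normals $u_i$. For $i\ne j$ put $c_{ij}=-(u_i,u_j)\geqslant0$. For a set $S$ of indices, let $G_S$ be the Gram matrix of the vectors $u_i$, $i\in S$, and let $P_S=\bigcap_{i\in S}F_i$. We use the following standard facts (see \cite{Vin85}).

\begin{itemize}
\item If $F_i$ and $F_j$ meet, then $c_{ij}=\cos\alpha_{ij}$, where $\alpha_{ij}$ is their dihedral angle. If they are disjoint, then $c_{ij}=\cosh\rho(F_i,F_j)>1$.
\item The set $P_S$ is non-empty if and only if $G_S$ is positive definite. In this case $S$ is called \emph{elliptic}, and $P_S$ is a face of codimension $|S|$. In particular, $P$ is simple.
\item Since $P$ is compact, a positive semidefinite matrix $G_S$ is positive definite.
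\end{itemize}

We call $i$ and $j$ \emph{joined} if $F_i$ and $F_j$ meet and are not orthogonal. If $P$ is a Coxeter polytope and $\alpha_{ij}=\pi/k$, then $k$ is the \emph{label} of the pair. The connected components of an elliptic set are then Coxeter diagrams of irreducible finite reflection groups.

As an example, the normals of a regular dodecahedron are $(\sqrt s,\sqrt{1+s}\,v)$, where $s>0$ and $v$ runs over the vertices of an icosahedron inscribed in the unit sphere. Its dihedral angle satisfies $\cos\alpha=s-(1+s)/\sqrt5$, and each of its ridges has width $s+(1+s)/\sqrt5=\varphi+\varphi^2\cos\alpha$.

\subsection{A bound for the distance between two facets}

Fix an interior point $O$ of $P$ and put
$$
y_i=-(O,u_i)=\sinh\rho(O,F_i)>0 .
$$

\begin{lemma}\label{lem:key}
Let $F_i$, $F_j$ be disjoint facets, and let $S$ be an elliptic set not containing $i$, $j$. Suppose that $\xi\in\R^S$ satisfies $\sum_{k\in S}\xi_ky_k\geqslant y_i+y_j$. Then
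$$
2c_{ij}-2<\xi^{\mathsf T}G_S\,\xi+2\sum_{k\in S}\xi_k(c_{ki}+c_{kj}).
$$
\end{lemma}

\begin{proof}
Write the right-hand side as $A+2B$, where $A=\xi^{\mathsf T}G_S\xi\geqslant0$. For some $s\in(0,1]$, the vector
$$
v=u_i+u_j-s\sum_{k\in S}\xi_ku_k
$$
is orthogonal to $O$. It is non-zero, because $u_i+u_j$ has negative square and $G_S$ is positive definite. The inner product is positive definite on $O^\perp$, so $(v,v)>0$. Therefore
$$
0<2c_{ij}-2<s^2A+2sB\leqslant s(A+2B).
$$
Thus $A+2B>0$, and the assertion follows from $s\leqslant1$.
\end{proof}

Taking $S=\{e\}$ and $\xi_e=2$, we recover a form of Nikulin's estimate.

\begin{corollary}\label{cor:nik}
Suppose that $y_e=\max_ky_k$. If $F_i$ and $F_j$ are disjoint facets adjacent to $F_e$, then $c_{ij}<3+2(c_{ei}+c_{ej})$.
\end{corollary}

A ridge whose framing facets meet has width $1$. In \S\,\ref{sec:A} and \S\,\ref{sec:B} we may therefore assume that the framing facets of the chosen edge are disjoint.

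\section{Proof of Theorem~\ref{thA}}\label{sec:A}

\subsection{The weighted outermost edge and an explicit bound}

Let $P\subset\HH^3$ be a compact Coxeter polytope. Put
$$
r(2)=1,\qquad r(3)=0.81,\qquad r(4)=0.76,\qquad r(k)=0.73\quad(k\geqslant5),
$$
and write $r_{ij}=r(k)$ when $\alpha_{ij}=\pi/k$. Among all edges $F_i\cap F_j$, choose one that maximizes $(y_i+y_j)/r_{ij}$. Denote it by $E=F_1\cap F_2$, and let $F_3$, $F_4$ be its framing facets. Put $c=c_{12}$, $T=c_{34}$, and
$$
\beta_j=c_{1j}+c_{2j},\quad \gamma_j=c_{2j}-c_{1j}\quad(j=3,4),\qquad B=\beta_3+\beta_4,\quad D=\gamma_3+\gamma_4 .
$$

\begin{proposition}\label{prop:formula}
For arbitrary $\delta_3,\delta_4\in[-\frac12,\frac12]$, put
$$
x_j=\frac{(\frac12-\delta_j)r_{1j}+(\frac12+\delta_j)r_{2j}}{r_{12}}-\frac12,\qquad X=x_3+x_4,\qquad\Delta=\delta_3+\delta_4 .
$$
Then
\begin{equation}\label{eq:formula}
T-1<X\bigl((1-c)X+B\bigr)+\Delta\bigl((1+c)\Delta-D\bigr).
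\end{equation}
\end{proposition}

\begin{proof}
For $i\in\{1,2\}$ and $j\in\{3,4\}$, the set $F_i\cap F_j$ is an edge. By the choice of $E$,
$$
y_j\leqslant\frac{r_{ij}}{r_{12}}(y_1+y_2)-y_i .
$$
Adding the inequalities for $i=1,2$ with the coefficients $\frac12-\delta_j$ and $\frac12+\delta_j$, we get
$$
y_j\leqslant(x_j+\delta_j)y_1+(x_j-\delta_j)y_2 .
$$
Now apply Lemma~\ref{lem:key} with $S=\{1,2\}$ and $\xi=(X+\Delta,X-\Delta)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thA}}

The three labels at a vertex of $P$ are, up to order, $(2,2,k)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. We choose $\delta_3$, $\delta_4$ differently according to whether $\alpha_{12}$ is a right angle.

\begin{proposition}\label{prop:right}
If $\alpha_{12}=\pi/2$, then $T<2.64$.
\end{proposition}

\begin{proof}
Let $\tau(\gamma)$ be the point of $[-\frac12,\frac12]$ nearest to $\gamma$, and take $\delta_j=\tau(\gamma_j)$. The functions $\tau(\gamma)$ and $\gamma-\tau(\gamma)$ are odd and non-decreasing. Hence $\Delta$ and $D-\Delta$ are both non-negative if $D\geqslant0$, and both non-positive if $D\leqslant0$. As $c=0$, the last term of \eqref{eq:formula} is non-positive, and so
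$$
T-1<(x_3+x_4)(x_3+x_4+\beta_3+\beta_4).
$$
The numbers $x_j>0$ and $\beta_j\geqslant0$ depend only on the unordered pair of labels of $\alpha_{1j}$, $\alpha_{2j}$. They have the following upper bounds.
$$
\begin{array}{c|c|c|c|c}
\text{labels}&(2,2)&(3,3)\text{ or }(2,k),\ k\geqslant3&(3,4)&(3,5)\\ \hline
x_j&0.5&0.31&0.275&0.246\\
\beta_j&0&1&1.208&1.31
\end{array}
$$
Among the ten unordered pairs of columns (repetitions allowed), the second and third give the largest product, namely $0.585\cdot2.793<1.634$.
\end{proof}

\begin{proposition}\label{prop:nonright}
If $\alpha_{12}=\pi/k$ with $k\geqslant3$, then $T<2.64$. If $k\geqslant6$, then $T<1.41$.
\end{proposition}

\begin{proof}
For $j=3,4$, one of the angles $\alpha_{1j}$, $\alpha_{2j}$ is right. Denote the other by $\pi/m_j$. Then $m_j\leqslant5$ for $k=3$, $m_j\leqslant3$ for $k=4,5$, and $m_j=2$ for $k\geqslant6$. We have $c=\cos(\pi/k)$ and $B=\cos(\pi/m_3)+\cos(\pi/m_4)$. After interchanging $F_1$ and $F_2$ if necessary, one of the following cases occurs.

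(a) $\alpha_{13}=\alpha_{24}=\pi/2$. Take $\delta_3=\frac12$ and $\delta_4=-\frac12$. Then \eqref{eq:formula} reads
$$
T-1<(1-c)X^2+XB,\qquad X=\frac{r(m_3)+r(m_4)}{r(k)}-1 .
$$

(b) $\alpha_{13}=\alpha_{14}=\pi/2$ and $m_3,m_4\geqslant3$. Here $D=B$. Take $\delta_3=\delta_4=\delta$, where $\delta=0.3$ for $k=3$ and $\delta=0.2$ for $k=4,5$. Then \eqref{eq:formula} reads
\begin{gather*}
T-1<(1-c)X^2+(X-2\delta)B+4(1+c)\delta^2,\\
X=\frac{1-2\delta+(\frac12+\delta)\bigl(r(m_3)+r(m_4)\bigr)}{r(k)}-1 .
\end{gather*}

Both bounds are symmetric in $m_3$, $m_4$. All their values are listed in Table~\ref{tab:A}, and none exceeds $1.64$. The largest one is $1.6357\ldots$, in case (b) with $k=4$.
\end{proof}

\begin{table}[ht]
\small
$$
\begin{array}{c|cccccccccc}
(m_3,m_4)&(2,2)&(2,3)&(3,3)&(2,4)&(2,5)&(3,4)&(3,5)&(4,4)&(4,5)&(5,5)\\ \hline
k=3,\ \mathrm{(a)}&1.08&1.38&1.50&1.52&1.57&1.58&1.59&1.63&1.63&1.63\\
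k=3,\ \mathrm{(b)}&&&1.64&&&1.63&1.60&1.60&1.57&1.53\\
k=4,\ \mathrm{(a)}&0.78&1.25&1.51\\
k=4,\ \mathrm{(b)}&&&1.64\\
k=5,\ \mathrm{(a)}&0.58&1.16&1.51\\
k=5,\ \mathrm{(b)}&&&1.63\\
k\geqslant6,\ \mathrm{(a)}&0.41
\end{array}
$$
\caption{Bounds for $T-1$, rounded up. Blank entries do not occur.}
\label{tab:A}
\end{table}

Propositions~\ref{prop:right} and~\ref{prop:nonright} prove Theorem~\ref{thA}.\qed

\section{Proof of Theorem~\ref{thB}}\label{sec:B}

Put $m=n-1\geqslant3$ and $w=\sqrt2$. For an elliptic set $S$, let $\ell(S)$ be the number of joined pairs in $S$. Among all edges $E=P_S$ of $P$, choose one that maximizes
\begin{equation}\label{eq:rule}
w^{\ell(S)}\prod_{i\in S}y_i .
\end{equation}
Number the facets so that $S=\{1,\dots,m\}$ and the framing facets are $F_n$, $F_{n+1}$. Put $T=c_{n,n+1}$. For $i\in S$, let $\deg i$ be the number of elements of $S$ joined to $i$, and put $\eta_i=w^{\deg i}$. We shall apply Lemma~\ref{lem:key} to a multiple of $\eta$.

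\begin{lemma}\label{lem:eta}
We have $\eta^{\mathsf T}G_S\,\eta\leqslant m$.
\end{lemma}

\begin{proof}
Since $2c_{ij}\geqslant1$ for joined pairs, a component of $S$ contributes at most $\sum\eta_i^2-\sum\eta_i\eta_j$, where the second sum is over its joined pairs. This expression equals $1$ for a single node, $2$ for two nodes, and $8-4\sqrt2<3$ for every longer path. Any other component is a tree with one branch node and three arms. The branch node contributes $8$. An arm, together with the edge attaching it, contributes $-2$ if it has one node and $6-6\sqrt2<-2$ otherwise. Thus no component contributes more than its number of nodes.
\end{proof}

For $j\in\{n,n+1\}$, let $k_j$ be the number of elements of $S$ joined to $j$, and put
$$
p_j=\frac{m}{w^{k_j}(m-k_j+k_j/w)},\qquad\beta_j=\sum_{i\in S}\eta_ic_{ij},\qquad q_j=p_j+2\beta_j .
$$

\begin{proposition}\label{prop:B}
We have $2m(T-1)<(p_n+p_{n+1})(q_n+q_{n+1})$.
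\end{proposition}

\begin{proof}
For $i\in S$, the set $(S\cup\{j\})\setminus\{i\}$ also defines an edge. Comparing the values of \eqref{eq:rule} at this edge and at $E$, we obtain $\eta_iy_i\geqslant w^{k_j-1}y_j$ if $i$ is joined to $j$, and $\eta_iy_i\geqslant w^{k_j}y_j$ otherwise. Summation over $i$ gives $y_j\leqslant\frac{p_j}m\sum_i\eta_iy_i$. It remains to apply Lemma~\ref{lem:key} with $\xi=(p_n+p_{n+1})\eta/m$ and to use Lemma~\ref{lem:eta}.
\end{proof}

We estimate $\beta_j$ from the classification of elliptic diagrams. A neighbour $i$ of $j$ that has valence $\nu$ in $S\cup\{j\}$ contributes $w^{\nu-1}c_{ij}$ to $\beta_j$. We have $k_j\leqslant3$, and $\beta_j=0$ if $k_j=0$.

Let $k_j=1$. For $\nu=1,2,3$, the number $c_{ij}$ is at most $1$, $\varphi/2$, $1/2$, respectively. Hence $2\beta_j\leqslant\varphi\sqrt2$.

Let $k_j=2$. If one of the two labels at $j$ exceeds $3$, the component of $j$ is a path. Then either the corresponding neighbour is an end of this path and $2\beta_j\leqslant\varphi+\sqrt2$, or the component has type $F_4$ and $2\beta_j=3$. If both labels equal $3$, then $2\beta_j\leqslant3$ unless the neighbours have valences $3$ and $2$. In this exceptional case $2\beta_j=2+\sqrt2$, and the component has at least six nodes, so $m\geqslant5$.

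Let $k_j=3$. All labels in the component equal $3$, and some neighbour of $j$ has valence $1$. Hence $2\beta_j\leqslant1+2\sqrt2$.

For fixed $k_j$, the number $p_j$ does not increase with $m$. Evaluating it at $m=3$, or at $m=5$ in the exceptional case, we obtain the following upper bounds.
$$
\begin{array}{c|c|c|c|c|c}
k_j&0&1&2&2\text{ (exceptional)}&3\\ \hline
p_j&1&0.784&0.622&0.567&0.5\\
q_j&1&3.072&3.654&3.981&4.329
\end{array}
$$
Among the fifteen unordered pairs of columns, the product in Proposition~\ref{prop:B} is largest for $k_n=k_{n+1}=1$. There it equals $1.568\cdot6.144<9.64$, and all other pairs give less than $9.53$. Therefore $T<1+4.82/m$.\qed

\begin{remark}
A weaker bound holds for every compact acute-angled polytope. Choose $E$ maximizing $\prod_{i\in S}y_i$, so that $y_n,y_{n+1}\leqslant y_i$ for all $i\in S$. For $j\in\{n,n+1\}$, the vector $u_j+\sum_{i\in S}c_{ij}u_i$ has positive square, whence $\sum_ic_{ij}^2<1$ and $\sum_ic_{ij}<\sqrt m$. Lemma~\ref{lem:key} with $\xi_i=2/m$ now gives a ridge of width less than $1+4/\sqrt{n-1}+2/(n-1)$.
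\end{remark}

\section{Arithmetic hyperbolic reflection groups}\label{sec:arith}

\subsection{Definitions and preliminaries}

Let $\F\subset\R$ be a totally real number field with ring of integers $\OOO_\F$. Let $L$ be a quadratic $\OOO_\F$-lattice of signature $(n,1)$ that is positive definite under all non-identity embeddings of $\F$. The automorphisms of $L$ preserving $\HH^n$ form a discrete group $\OOO'(L)$ of finite covolume, which is cocompact if $\F\ne\Q$. A reflection group is \emph{arithmetic with ground field} $\F$ if it is commensurable with such a group.

Let $\Gamma$ be an arithmetic reflection group with ground field $\F\ne\Q$ and Coxeter polytope $P$. Put $a_{ij}=2c_{ij}$. We need the following results of Vinberg \cite{Vin67} (see also \cite[\S\S\,2--3]{Bel16}).

\begin{itemize}
\item[(V1)] The numbers $a_{ij}$ are totally real, and all cyclic products $a_{i_1i_2}a_{i_2i_3}\cdots a_{i_ki_1}$ belong to $\OOO_\F$. In particular, $a_{ij}^2\in\OOO_\F$.
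\item[(V2)] If $\sigma$ is an embedding of the field generated by the $a_{ij}$ that is not the identity on $\F$, then $\sigma$ takes the Gram matrix of $P$ to a positive semidefinite matrix.
\item[(V3)] The lattice $L$ can be chosen so that $\Gamma\subset\OOO'(L)$ and every $u_i$ is proportional to a vector of $L$.
\end{itemize}

From now on, $\sigma$ denotes an arbitrary embedding as in (V2), and $x^\sigma$ is the image of $x$.

\subsection{State of the art}

We use the following theorem.

\begin{theorem}[Linowitz \cite{Lin18}; Belolipetsky and Linowitz \cite{BL14}]\label{th:low}
The ground field of an arithmetic reflection group in $\HH^2$ has degree at most $7$. In $\HH^3$ it has degree at most $9$.
\end{theorem}

In higher dimensions, Nikulin \cite{Nik07} proved that either the ground field already occurs in dimension $2$ or $3$, or its degree is at most a constant $N(14)$ defined by diagrams with four nodes. He then showed that $N(14)\leqslant25$ by estimating the norms of values of auxiliary polynomials \cite{Nik11}.

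We keep this scheme, but we do not estimate $N(14)$. Instead we show that, if the field does not occur in a lower dimension, then one of a few particular diagrams appears at the outermost facet. Some of them contain two bounded distances, which allows us to use polynomials in two variables.

\subsection{Methods of bounding the degree}

Let $\Pi$ be the plane of a face of $P$ with $2\leqslant\dim\Pi<n$. We call the face \emph{reflective} if the group induced on $\Pi$ by its stabilizer in $\Gamma$ contains a cocompact reflection group. This holds, in particular, if the induced group contains the reflections in all facets of the face. See \cite{BK21} for related results on arithmeticity of faces.

\begin{lemma}\label{lem:descent}
If $P$ has a reflective face of dimension $k$, then $\F$ is the ground field of an arithmetic reflection group in $\HH^k$.
\end{lemma}

\begin{proof}
By (V3), the linear span $U$ of $\Pi$ is defined over $\F$. The lattice $L\cap U$ has signature $(k,1)$, and it is positive definite under the non-identity embeddings. The cocompact reflection group in question lies in the discrete group $\OOO'(L\cap U)$, so it has finite index there.
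\end{proof}

\begin{lemma}\label{lem:norm}
Each of the following conditions implies that $[\F:\Q]\leqslant9$. Here $a$, $b$ denote numbers of the form $a_{ij}$, and inequalities involving $\sigma$ are required for every $\sigma$.
\begin{itemize}
\item[(i)] Some $z\in\OOO_\F$ satisfies $1<z\leqslant188$ and $-\frac14\leqslant z^\sigma\leqslant\frac54$.
\item[(ii)] $2<a<8$ and $(a^2)^\sigma\leqslant\frac32$.
\item[(iii)] $2<a,b<8$ and $(a^2+b^2)^\sigma\leqslant2$.
\item[(iv)] $2<a,b<8$, $ab\in\OOO_\F$, and $(a^2+ab+b^2)^\sigma\leqslant\frac32$.
\end{itemize}
\end{lemma}

\begin{proof}
In each case we find a non-zero $\theta\in\OOO_\F$ and a number $\varepsilon\in(0,1)$ such that $|\theta^\sigma|\leqslant\varepsilon$ and $|\theta|<\varepsilon^{-9}$. For $d=[\F:\Q]$ this gives $1\leqslant|N_{\F/\Q}(\theta)|<\varepsilon^{d-10}$, so $d\leqslant9$.

(i) Take $\theta=z(z-1)$ and $\varepsilon=5/16$. We have $0<\theta\leqslant188\cdot187=35156<(16/5)^9$.

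(ii) Take $\theta=a^2(a^2-1)^4$. The maximum of $x(x-1)^4$ on $[0,\frac32]$ is $\varepsilon=3/32$, and $0<\theta<2^{30}<(32/3)^9$.

(iii) Put $x_1=a^2$, $x_2=b^2$, $x_3=2-a^2-b^2$, and $\theta=\prod_ix_i(x_i-1)$. The numbers $x_i^\sigma$ are non-negative and have sum $2$. If none of them exceeds $1$, then $|\theta^\sigma|\leqslant1/64$. Otherwise two of them have mean $s<\frac12$ and the third equals $2-2s$. In this case
$$
|\theta^\sigma|\leqslant2s^2(1-s)^2(1-2s)\leqslant\frac2{25\sqrt5}<\frac1{27}.
$$
Thus we can take $\varepsilon=1/27$, since $0<|\theta|<64^4\cdot128^2=2^{38}<27^9$.

(iv) Put $s=a^2+ab+b^2$, $t=s-1$, $Q=a^2b^2(a+b)^2$, and $\theta=Q(Q-t)t^4$. These numbers lie in $\OOO_\F$. We have $0<t<Q<2^{20}$ and $t<2^8$, so $0<\theta<2^{72}$. We show that $\varepsilon=2^{-8}$ is suitable.

For the rest of the proof, the same letters denote the images under $\sigma$. Then $0\leqslant s\leqslant\frac32$. The cubic with real roots $a$, $b$, $-a-b$ has non-negative discriminant, so $0\leqslant Q\leqslant4s^3/27$. If $t\leqslant0$, then $0\leqslant Q-t\leqslant1$, and
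$$
|\theta|\leqslant\tfrac4{27}\,s^3(1-s)^3\leqslant\tfrac1{432}.
$$
If $0\leqslant t\leqslant\frac12$, it suffices to check that $|Q(Q-t)|\leqslant1/16$. For $Q\leqslant t$ this follows from $Q(t-Q)\leqslant t^2/4$. For $Q>t$, convexity gives $Q\leqslant4(1+t)^3/27\leqslant(4+19t)/27$, and therefore
$$
Q(Q-t)\leqslant\frac{(4+19t)(4-8t)}{729}<\frac{20}{729}<\frac1{16}.
$$
This completes the proof.
\end{proof}

Bounds for the conjugates will be obtained as follows. Suppose that $S\cup\{i\}$ and $S\cup\{j\}$ are elliptic and have only the labels $2$ and $3$. Let $C=2G_S$ be the Cartan matrix of $S$, and let $v_i=(a_{ki})_{k\in S}$, $v_j=(a_{kj})_{k\in S}$. These have integer entries. By (V2), the Schur complement of $C$ in $2G^\sigma_{S\cup\{i,j\}}$ is positive semidefinite. Hence
\begin{equation}\label{eq:schur}
\bigl(a_{ij}^\sigma+v_i^{\mathsf T}C^{-1}v_j\bigr)^2\leqslant\bigl(2-v_i^{\mathsf T}C^{-1}v_i\bigr)\bigl(2-v_j^{\mathsf T}C^{-1}v_j\bigr).
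\end{equation}
Moreover, if $i$ and $j$ are connected by a path with all labels $3$, then $a_{ij}\in\OOO_\F$ by (V1).

\section{Proof of Theorem~\ref{thC}}\label{sec:C}

Suppose that a field $\F$ of degree at least $10$ is the ground field of an arithmetic reflection group $\Gamma$ in $\HH^n$. Choose $\Gamma$ with $n\geqslant2$ minimal. Then $n\geqslant4$ by Theorem~\ref{th:low}. The polytope $P$ of $\Gamma$ is compact, and by Lemma~\ref{lem:descent} it has no reflective faces. In this section we denote facets by their indices.

\subsection{Reduction to the angles $\pi/2$ and $\pi/3$}

The first part of the next lemma rests on a special case of Borcherds' observation on faces of Coxeter polytopes \cite[Example~5.6]{Bor98}.

\begin{lemma}\label{lem:flag}
All dihedral angles of $P$ equal $\pi/2$ or $\pi/3$. Every set of pairwise meeting facets of $P$ is elliptic.
\end{lemma}

\begin{proof}
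Suppose that $\{i,j\}$ has label $k\geqslant4$, and let $P_{\{i,j,h\}}$ be a facet of $P_{\{i,j\}}$. The reflections in $i$, $j$, $h$ generate a group of type $I_2(k)\times A_1$, $B_3$ or $H_3$. In the first case take the reflection in $h$, and in the other two take the central element $-1$ of this group. The chosen element preserves the plane of $P_{\{i,j\}}$ and induces on it the reflection in $P_{\{i,j,h\}}$. Hence $P_{\{i,j\}}$ is reflective, a contradiction.

It follows that a set of pairwise meeting facets has a rational Gram matrix. This matrix is positive semidefinite by (V2), and hence positive definite.
\end{proof}

Consequently, no three facets are pairwise joined, the framing facets of every edge are disjoint, and no $2$-face is a triangle. Moreover, non-adjacent sides of a $2$-face are cut out by disjoint facets.

Fix an interior point $O$ and a facet $e$ with $y_e$ maximal.

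\subsection{Subdiagrams $A_3$ at the outermost facet}

\begin{proposition}\label{prop:end}
The node $e$ is not an end of an elliptic subdiagram of type $A_3$.
\end{proposition}

\begin{proof}
Suppose that $\{e,f,g\}$ is such a subdiagram, with middle node $f$. Take a vertex of $P_{\{e,f,g\}}$. From the $n\geqslant4$ facets through it, omit $f$ and one facet different from $e$, $f$, $g$. The remaining facets define a $2$-face lying in $e$ and $g$. Its sides are cut out by facets $f,h_1,\dots,h_k$, in this cyclic order, where $k\geqslant3$.

\emph{Step 1.} Let $h$ be one of $h_2,\dots,h_{k-1}$, and put $a=a_{fh}$. The facets $f$ and $h$ are disjoint, and Corollary~\ref{cor:nik} gives
$$
2<a<8+2a_{eh}\leqslant10 .
$$
Put $\nu=a_{eh}+a_{gh}\in\{0,1,2\}$. By \eqref{eq:schur} with $S=\{e,g\}$,
$$
(a^\sigma+\nu/2)^2\leqslant2-\nu/2 .
$$
If $\nu\ne0$, then $a\in\OOO_\F$. Lemma~\ref{lem:norm}(i) then applies to $z=a^2+a<110$ for $\nu=1$, and to $z=(a+1)^2<121$ for $\nu=2$, which contradicts the choice of $\F$. Hence each of $h_2,\dots,h_{k-1}$ is orthogonal to $e$ and $g$, and it satisfies $2<a_{fh}<8$.

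\emph{Step 2.} Suppose that $k\geqslant4$. Put $a=a_{fh_2}$, $b=a_{fh_3}$, and $\mu=a_{h_2h_3}\in\{0,1\}$. Twice the Gram matrix of the vectors $u_f+\frac12(u_e+u_g)$, $u_{h_2}$, $u_{h_3}$ is
$$
\begin{pmatrix}1&-a&-b\\-a&2&-\mu\\-b&-\mu&2\end{pmatrix},
$$
and its image under $\sigma$ is positive semidefinite by (V2). For $\mu=0$ we get $(a^2+b^2)^\sigma\leqslant2$. For $\mu=1$ we get $(a^2+ab+b^2)^\sigma\leqslant\frac32$, and $ab$ is a cyclic product. Both cases are excluded by Lemma~\ref{lem:norm}(iii),(iv).

\emph{Step 3.} Thus $k=3$. Put $h=h_2$ and $a=a_{fh}$. Each of the pairs $u_f,u_h$ and $u_{h_1},u_{h_3}$ spans a plane of signature $(1,1)$, and two such planes in $\R^{n,1}$ cannot be orthogonal. Hence some $l\in\{h_1,h_3\}$ is joined to $f$ or to $h$. The set $\{e,f,g,l\}$ is elliptic and so contains no cycle. Therefore $l$ is joined to at most one of $e$, $f$, $g$. Inequality \eqref{eq:schur} with $S=\{e,g,l\}$ gives the following.
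$$
\begin{array}{l|l}
\text{nodes among }e,f,g,h\text{ joined to }l&\text{inequality}\\ \hline
f&(a^\sigma)^2\leqslant1\\
h&(a^\sigma)^2\leqslant3/2\\
f\text{ and }h&(a^\sigma+1/2)^2\leqslant3/4\\
h\text{ and one of }e,g&(a^\sigma+1/3)^2\leqslant10/9
\end{array}
$$
The first two rows are excluded by Lemma~\ref{lem:norm}(ii). In the last two rows we have $a\in\OOO_\F$ and $(a^\sigma+\frac12)^2\leqslant\frac32$, because $\frac{\sqrt{10}}3+\frac16<\sqrt{3/2}$. They are excluded by Lemma~\ref{lem:norm}(i) with $z=a^2+a$.
\end{proof}

\subsection{The facets joined to the outermost facet}

Let $\Lambda$ be the graph whose nodes are the facets joined to $e$, two nodes being adjacent if the facets meet. Such facets are orthogonal, since no three facets are pairwise joined. The next argument is a geometric form, in the case we need, of the description of normalizers of parabolic subgroups by Brink and Howlett \cite{BH99} and Borcherds \cite{Bor98}.

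\begin{proposition}\label{prop:cycle}
The graph $\Lambda$ contains a cycle.
\end{proposition}

\begin{proof}
If $\Lambda$ were empty, every facet adjacent to $e$ would be orthogonal to it, and $e$ would be reflective. So there is a node $f_0\in\Lambda$. The plane $\Pi$ of $P_{\{e,f_0\}}$ is tiled by $(n-2)$-faces of the polytopes $\gamma P$, $\gamma\in\Gamma$. The mirrors of $\Gamma$ orthogonal to $\Pi$ define a reflection group in $\Pi$. Its chamber $K$ containing $P_{\{e,f_0\}}$ is unbounded, because this face is not reflective. Hence the interior of $K$ contains arbitrarily long segments that start inside $P_{\{e,f_0\}}$ and avoid the faces of codimension $2$ of the tiling.

Suppose that such a segment leaves a tile $\gamma P_{\{e,f\}}$, where $f\in\Lambda$, through its facet $\gamma P_{\{e,f,g\}}$. The segment crosses no mirror orthogonal to $\Pi$, so $g$ is joined to $e$ or to $f$. Thus $\{e,f,g\}$ has type $A_3$. By Proposition~\ref{prop:end}, its middle node is $e$, so $g$ is adjacent to $f$ in $\Lambda$.

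The longest element $w_0$ of this group of type $A_3$ fixes $P_{\{e,f,g\}}$ pointwise and acts by
$$
u_e\mapsto-u_e,\qquad u_f\mapsto-u_g,\qquad u_g\mapsto-u_f .
$$
It therefore maps $P_{\{e,g\}}$ into the plane of $P_{\{e,f\}}$, to the other side of $P_{\{e,f,g\}}$. Hence the next tile along the segment is $\gamma w_0P_{\{e,g\}}$. The segment enters it through the facet corresponding to $f$, and can leave it only through a different facet.

The tiles along the segment thus define a walk in $\Lambda$ without backtracking. Since the tiles have bounded diameter, there are arbitrarily long walks of this kind. This is impossible in a finite forest.
\end{proof}

\begin{lemma}\label{lem:path}
Let $g$, $h$ be distinct neighbours of a node $f$ in $\Lambda$. If $y_g\leqslant y_f$, then $g$ and $h$ are adjacent in $\Lambda$.
\end{lemma}

\begin{proof}
Suppose that the facets $g$ and $h$ are disjoint, and put $a=a_{gh}\in\OOO_\F$. We have $y_g+y_h\leqslant y_f+y_e$. Lemma~\ref{lem:key} with $S=\{e,f\}$ and $\xi=(1,1)$ gives $a-2<1+2$, so $2<a<5$. By \eqref{eq:schur} with the same $S$, we have $(a^\sigma+\frac23)^2\leqslant\frac{16}9$, that is, $-2\leqslant a^\sigma\leqslant\frac23$. Hence $z=a^2(a+2)$ satisfies $16<z<175$ and $0\leqslant z^\sigma\leqslant\frac{32}{27}$. This is excluded by Lemma~\ref{lem:norm}(i).
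\end{proof}

We can now finish the proof. Take a shortest cycle of $\Lambda$, and apply Lemma~\ref{lem:path} to its node with the largest value of $y$. The two neighbours of this node on the cycle are adjacent, so the cycle is a triangle $f_1,f_2,f_3$. Number it so that $y_{f_3}\leqslant y_{f_1}$ and $y_{f_3}\leqslant y_{f_2}$.

The set $\{e,f_1,f_2,f_3\}$ is elliptic of type $D_4$. Take a vertex of the corresponding face and omit $f_3$ from the facets through it. We obtain an edge lying in $e$, $f_1$, $f_2$, with framing facets $f_3$ and $h$, say. These two facets are disjoint.

If $h$ were joined to $e$, then $f_3$ and $h$ would be non-adjacent neighbours of $f_1$ in $\Lambda$, contrary to Lemma~\ref{lem:path}. So $h$ is orthogonal to $e$. By Proposition~\ref{prop:end}, it is then orthogonal to $f_1$ and $f_2$ as well.

Put $a=a_{f_3h}$ and $S=\{e,f_1,f_2\}$. Lemma~\ref{lem:key} applies with $\xi=(1,\frac12,\frac12)$ and gives $a-2<\frac12+1$, so $2<a<\frac72$. Inequality \eqref{eq:schur} gives $(a^\sigma)^2\leqslant2$. Hence $z=(a^2-1)^2\in\OOO_\F$ satisfies $9<z<127$ and $0\leqslant z^\sigma\leqslant1$. By Lemma~\ref{lem:norm}(i), $[\F:\Q]\leqslant9$. This contradiction proves Theorem~\ref{thC}.\qed

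\end{document}
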